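\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[a4paper,margin=2.7cm]{geometry}

\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Irr}{\operatorname{Irr}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\sol}{\operatorname{Sol}}

\newtheorem*{Ithm}{Theorem}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{thm}[lemma]{Theorem}
\newtheorem{cor}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{hyp}[lemma]{Hypothesis}
\newtheorem*{hypA}{Hypothesis A}
\newtheorem*{hypB}{Hypothesis B}

\title{A Brauer--Fowler Theorem for the Prime Three}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove, without the classification of finite simple groups, that a non-abelian finite simple group with an element or an automorphism of order three whose centralizer has order $n$ has order at most $c^{n^3}$, where $c$ is an absolute constant. We also show that a non-trivial finite group $G$ with at least $|G|/n$ solutions of $g^3=1$ has a non-principal irreducible character of degree less than $(3n)^{18}$. As an application, we remove the classification from the structure theorem for finite and locally finite groups admitting an automorphism of order three with few fixed points.
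\end{abstract}

\section*{Introduction}

In \cite{BF}, Brauer and Fowler proved the theorem on which the study of simple groups through their involution centralizers rests.

\begin{Ithm}
Let $G$ be a non-abelian finite simple group with at least $|G|/n$ involutions. Then $|G|\leq \lfloor n(n+1)/2\rfloor!$. In particular, this holds if some involution has a centralizer of order $n$.
\end{Ithm}

One therefore knows in advance that a characterization by an involution centralizer has only finitely many simple solutions. For characterizations by centralizers of elements of odd order, no such guarantee has been available independently of the classification of finite simple groups. There are two classical partial results for the prime three. Feit and Thompson \cite{FT} determined the groups with a self-centralizing subgroup of order three, and Higman \cite{Higman} proved the following.

\begin{Ithm}
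For each $n$, only finitely many finite simple groups $G$ have at least two conjugacy classes of elements of order three and satisfy $|C_G(g)|\leq n$ for every element $g$ of order three.
\end{Ithm}

Astill's thesis \cite{Astill} takes this as evidence that simple groups can be recognized from their $3$-centralizers without the classification, and carries out such recognitions for $\mathrm{Alt}(9)$, two extensions of $\Omega_8^+(2)$ and the Harada--Norton group. The full analogue of the Brauer--Fowler theorem, in which only one centralizer is bounded, is known to follow from the classification. This is due to Fong \cite{Fong} for elements of prime order, and to Hartley and Kuzucuo\u{g}lu \cite{HK} and Hartley \cite{Hartley} for arbitrary elements and automorphisms. The recent variants in \cite{DES,Skresanov} also use the classification. We know of no classification-free proof for any odd prime, and our first theorem supplies one for the prime three.

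\begin{thmA}
Let $G$ be a non-abelian finite simple group, let $x$ be an automorphism of $G$ of order three, inner or outer, and set $n:=|C_G(x)|$. Then either
\begin{enumerate}[$(i)$]
\item $G$ has a non-principal irreducible character of degree less than $2n^{3/2}$; or
\item $\log|G|\leq 22000\,n^{5/2}(\log n)^2$.
\end{enumerate}
In particular, $|G|\leq c^{n^3}$ for an absolute constant $c$.
\end{thmA}

Thus both of the extra assumptions in Higman's theorem may be dropped. Any hypothesis which bounds the order of a single $3$-centralizer, or of a strongly $3$-embedded subgroup, is satisfied by only finitely many simple groups. This applies, for example, to the hypothesis studied in Chapter 3 of \cite{Astill}, even with its fusion condition deleted. No proof in this paper uses a classification theorem of any kind, or the odd order theorem.

Like Feit, Thompson and Higman, we start from triples of elements of order three with product $1$, which generate groups with an abelian normal subgroup of index at most three. In Section \ref{sec:count} we count these triples with structure constants and find that they are abundant unless $G$ has a character of small degree. That large simple groups have no such characters, by Jordan's theorem, is an observation exploited by Gowers \cite{Gowers}. Recently Putignano and Vannacci \cite{PV} counted the same triples with the triangle removal lemma, in order to compare the probabilities of the laws $g^3=1$ and $[g,h,h]=1$. The new step is taken in Section \ref{sec:A}. We show that an abundance of triples produces a proper subgroup $H$, of order at least $(|G|/4n^3)^{1/2}$, which meets each of its conjugates in a subgroup of bounded index. Subgroups with this property were studied by Schlichting \cite{Schlichting} and by Bergman and Lenstra \cite{BL}. Here the small centralizer of $x$ allows us to bound $|H|$ directly.

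Brauer and Fowler needed only a large number of involutions, and their argument gives a subgroup, and so a character, whose index or degree is polynomial in $n$. In Section \ref{sec:B} we prove a theorem of the same form for the prime three.

\begin{thmB}
Let $G$ be a non-trivial finite group and let $x$ be an automorphism of $G$ with $x^3=1$. Suppose that at least $|G|/n$ elements $g\in G$ satisfy $gg^xg^{x^2}=1$. Then $G$ has a non-principal irreducible character of degree less than $(3n)^{18}$.
\end{thmB}

The hypothesis holds if $|C_G(x)|\leq n$ and, taking $x=1$, if the equation $g^3=1$ has at least $|G|/n$ solutions. Hence the proportion of elements of order three in a finite simple group tends to zero as the order of the group grows. This is the case of the word $g^3$ in a theorem which Dixon, Pyber, Seress and Shalev \cite{DPSS} proved using the classification. Our proof needs an estimate for three-term progressions in cosets, which we obtain by the method of Tao \cite{Tao}, Peluse \cite{Peluse} and Bhangale, Harsha and Roy \cite{BHR}.

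In Section \ref{sec:C} we pass to arbitrary groups. The first part of the next theorem was previously obtained by combining Fong's theorem with results on soluble groups \cite{HM,Khukhro,Pettet}; what is new is its independence of the classification.

\begin{thmC}
There are a constant $c_0$ and a function $f$ for which the following hold.
\begin{enumerate}[$(i)$]
\item A finite or locally finite group admitting an automorphism of order three with at most $n$ fixed points has a normal subgroup of index at most $f(n)$ which is nilpotent of class at most $c_0$.
\item A finite group $G$ with at least $|G|/n$ solutions of $g^3=1$ has a soluble normal subgroup of index at most $f(n)$.
\end{enumerate}
\end{thmC}

We close with the limits of the method. It does not reach primes $p\geq 5$, since the $(p,p,p)$ triangle group is then hyperbolic and Lemma \ref{triangle} has no counterpart. We also do not obtain a polynomial bound for $|G|$. The exponent $n^3$ in Theorem A comes from Jordan's theorem, so better classification-free bounds there would improve it. We have not tried to optimize the exponent $18$ in Theorem B. The groups $\mathrm{SL}_2(q)$ with $q$ even show that it cannot be lowered below $1$.

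Groups are finite except in Theorem C$(i)$, and logarithms are to base two. We write $g^h=h^{-1}gh$, and $\sol(G)$ denotes the largest soluble normal subgroup of $G$. For $G\neq1$, $d(G)$ is the least degree of a non-principal irreducible complex character of $G$. The symbol $\E$ denotes the average over a finite set, and the norm of a function $\varphi$ is $\|\varphi\|:=(\E|\varphi|^2)^{1/2}$, the average being taken over its domain. The \emph{density} of a subset $U$ of a coset of $G$ is $|U|/|G|$.

\section{Preliminary Results}

None of the results quoted in this section depends on the classification.

\subsection{General Group Theoretic Results}

\begin{thm}[Burnside, Neumann \cite{Neumann}]\label{fpf}
If a group $B$ has an automorphism $x$ with $x^3=1$ and $C_B(x)=1$, then $B$ is nilpotent of class at most two.
\end{thm}

\begin{thm}[Zenkov; see {\cite[Theorem 2.18]{Isaacs}}]\label{zenkov}
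Let $A$ be an abelian subgroup of a group $G$ with trivial Fitting subgroup. Then $A\cap A^g=1$ for some $g\in G$.
\end{thm}

The next result is needed only for Theorem C$(i)$.

\begin{thm}[Hartley--Meixner \cite{HM}, Pettet \cite{Pettet}, Khukhro {\cite[Theorem 5.3.1]{Khukhro}}]\label{soluble}
There are a constant $c_0$ and a function $f_0$ with the following property. If a soluble group has an automorphism $x$ with $x^3=1$ and at most $n$ fixed points, then it has a subgroup of index at most $f_0(n)$ which is nilpotent of class at most $c_0$.
\end{thm}

\begin{lemma}\label{growth}
Let $R$ be a generating set of a group $G$ with $1\in R=R^{-1}$, and let $j\geq0$. Then either $R^{3j+1}=G$ or $|R^{3j+1}|\geq(j+1)|R|$.
\end{lemma}
\begin{proof}
Suppose that $R^{3j+1}\neq G$. For $0\leq i\leq j$ we can then choose $g_i$ of length exactly $3i$ as a word in $R$. The elements of $Rg_i$ have length between $3i-1$ and $3i+1$, so the sets $Rg_i$ are disjoint subsets of $R^{3j+1}$.
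\end{proof}

\begin{lemma}\label{delta}
Let $H$ be a subgroup of a group $\Gamma$ and set $\delta(g):=[H:H\cap H^g]$ for $g\in\Gamma$. Then $\delta(g^{-1})=\delta(g)$ and $\delta(gh)\leq\delta(g)\delta(h)$ for all $g,h\in\Gamma$.
\end{lemma}
\begin{proof}
The first statement holds because $H\cap H^{g^{-1}}$ is conjugate to $H\cap H^g$. For the second, $H\cap H^h$ has index $\delta(h)$ in $H$, and
\[[H\cap H^h:H\cap H^h\cap H^{gh}]\leq[H^h:H^h\cap H^{gh}]=\delta(g).\qedhere\]
\end{proof}

\subsection{Representation Theoretic Results}

We use Jordan's theorem with the bound given by M\"uller \cite{Muller}.

\begin{thm}[Jordan]\label{jordan}
A finite subgroup of $\mathrm{GL}_d(\mathbb{C})$ has an abelian normal subgroup of index at most $25^{d^2}$. In particular, $|G|\leq25^{d(G)^2}$ for every non-abelian simple group $G$.
\end{thm}

For functions $\varphi,\psi$ on a group $G$, set $(\varphi*\psi)(g):=\E_{h\in G}\,\varphi(h)\psi(h^{-1}g)$.

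\begin{thm}[Gowers \cite{Gowers}, Babai--Nikolov--Pyber \cite{BNP,NP}]\label{gowers}
Let $G\neq1$ be a group and set $D:=d(G)$.
\begin{enumerate}[$(i)$]
\item If $\varphi$ or $\psi$ has mean zero, then $\|\varphi*\psi\|\leq D^{-1/2}\|\varphi\|\|\psi\|$.
\item If $X\subseteq G$ and $|X|>D^{-1/3}|G|$, then $X^3=G$.
\end{enumerate}
\end{thm}

\begin{cor}\label{cosets}
Let $1\neq G\trianglelefteq\Gamma$, let $X$ and $Y$ be cosets of $G$ in $\Gamma$, and let $\varphi:X\to\mathbb{R}$ and $\psi:Y\to\mathbb{R}$. Each of the functions
\[g\mapsto\E_{u\in X}\,\varphi(u)\psi(gu)\quad(g\in YX^{-1}),\qquad
g\mapsto\E_{u\in X}\,\varphi(u)\psi(ug)\quad(g\in X^{-1}Y)\]
has mean $(\E\varphi)(\E\psi)$, and differs from this constant by a function of norm at most $d(G)^{-1/2}\|\varphi\|\|\psi\|$.
\end{cor}
\begin{proof}
The value of the mean is clear. Replacing $\varphi$ by $\varphi-\E\varphi$ subtracts this constant and does not increase $\|\varphi\|$, so we may assume that $\E\varphi=0$. Choose $s\in X$ and $t\in Y$. For $g_0\in G$, the value of the first function at $tg_0s^{-1}$ is the value at $g_0$ of the convolution of $v\mapsto\psi(tv)$ with $v\mapsto\varphi(sv^{-1})$. The value of the second at $s^{-1}g_0t$ is the value at $g_0$ of the convolution of $v\mapsto\varphi(v^{-1}s)$ with $v\mapsto\psi(vt)$. Now apply Theorem \ref{gowers}$(i)$.
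\end{proof}

\section{A Counting Hypothesis}\label{sec:count}

Theorems A and B share their first step, which we carry out under the following hypothesis.

\begin{hyp}\label{hyp}
Let $G\neq1$ be a group and let $\Gamma:=G\rtimes\langle x\rangle$, where $x$ has order three. Suppose that the set
\[T:=\{a\in Gx\mid a^3=1\}\]
has at least $|G|/n$ elements. Set $D:=d(G)$.
\end{hyp}

The automorphism which $x$ induces on $G$ may be inner, or trivial. Since $x^G\subseteq T$, the hypothesis holds whenever $|C_G(x)|\leq n$. Also $(gx^{-1})^3=gg^xg^{x^2}$ for $g\in G$, and inversion maps $Gx^{-1}$ onto $Gx$. Hence $|T|$ is the number of solutions of the equation in Theorem B.

For $y\in G$ we define
\[S(y):=\{a\in Gx\mid a^3=(ay)^3=(a^2y)^3=1\}.\]
The following calculation is classical; compare \cite{FT} and \cite{PV}.

\begin{lemma}\label{triangle}
If $a\in S(y)$, then $y$, $y^a$ and $y^{a^2}$ commute with one another and their product is $1$.
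\end{lemma}
\begin{proof}
As $a^3=1$, we have $1=(ay)^3=y^{a^2}y^ay$ and $1=(a^2y)^3=y^ay^{a^2}y$. So $y^a$ commutes with $y^{a^2}$, and conjugation by $a$ and $a^2$ gives the other two pairs.
\end{proof}

\begin{lemma}\label{many}
Assume Hypothesis \ref{hyp} and suppose that $D\geq2n^{3/2}$. Then there exists $1\neq y\in G$ with $|S(y)|\geq|G|/(4n^3)$.
\end{lemma}
\begin{proof}
Let $N$ be the number of triples in $T\times T\times T$ with product $1$. Each such triple can be written uniquely as $(a,ay,(a^2y)^{-1})$ with $y\in G$ and $a\in S(y)$, and every triple of this form is counted. Hence $N=\sum_{y\in G}|S(y)|$.

The set $T$ is a union of conjugacy classes of $\Gamma$. Writing $\chi(T):=\sum_{a\in T}\chi(a)$, the structure constant formula and the orthogonality relations give
\[N=\frac1{|\Gamma|}\sum_{\chi\in\Irr(\Gamma)}\frac{\chi(T)^3}{\chi(1)}
\qquad\text{and}\qquad\sum_{\chi\in\Irr(\Gamma)}|\chi(T)|^2=|\Gamma||T|.\]
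The three linear characters of $\Gamma/G$ together contribute $|T|^3/|G|$ to $N$. Every other irreducible character of $\Gamma$ has degree at least $D$.

Let $\lambda$ be a faithful linear character of $\Gamma/G$. If $\chi(T)\neq0$, then $\chi$ does not vanish on $Gx$, so $\chi$, $\lambda\chi$ and $\lambda^2\chi$ are distinct. These three characters contribute equally to the second sum. Therefore $|\chi(T)|^2\leq|\Gamma||T|/3=|G||T|$ for all $\chi$. It follows that the characters which do not have $G$ in their kernel contribute at most $(|G||T|)^{1/2}|T|/D$ in absolute value to $N$. With $\alpha:=|T|/|G|\geq1/n$, we obtain
\[N\geq\left(\alpha^3-\frac{\alpha^{3/2}}{D}\right)|G|^2\geq\frac{\alpha^3}{2}|G|^2.\]
Finally, $|G|>D^2\geq4\alpha^{-2}$, and so $|S(1)|=\alpha|G|\leq\alpha^3|G|^2/4$. Thus $\sum_{y\neq1}|S(y)|\geq\alpha^3|G|^2/4$, and the lemma follows.
\end{proof}

\section{Simple Groups with a Small 3-Centralizer}\label{sec:A}

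In this section we prove Theorem A, and we assume the following throughout.

\begin{hypA}
The group $G$ is non-abelian and simple, $x$ is an automorphism of $G$ of order three, $\Gamma:=G\rtimes\langle x\rangle$ and $n:=|C_G(x)|$. Furthermore, $D:=d(G)\geq2n^{3/2}$.
\end{hypA}

Hypothesis \ref{hyp} holds, and $n\geq2$ by Theorem \ref{fpf}. We first show that the small centralizer restricts every proper subgroup of $G$.

\begin{lemma}\label{base}
Let $M<G$. Then some family of at most $12\log n$ conjugates of $M$ in $\Gamma$ has trivial intersection.
\end{lemma}
\begin{proof}
As $G$ is simple, no non-trivial subgroup lies in every conjugate of $M$. Starting from $C_G(x)$, we may therefore intersect with one conjugate of $M$ after another, at least halving the order each time, until the trivial group is reached. This gives conjugates $M_1,\dots,M_r$ of $M$ with $1\leq r\leq\log n$ and $C_G(x)\cap M_1\cap\dots\cap M_r=1$. Set
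\[B:=\bigcap_{i=1}^r\bigl(M_i\cap M_i^x\cap M_i^{x^2}\bigr).\]
Then $x$ normalizes $B$ and $C_B(x)=1$. By Theorem \ref{fpf}, $B'$ is abelian, so by Theorem \ref{zenkov} there is $g\in G$ with $B'\cap(B')^g=1$. The group $A:=B\cap B^g$ has $A'\leq B'\cap(B')^g$ and is therefore abelian. Applying Theorem \ref{zenkov} again, we find $h\in G$ with $A\cap A^h=1$. This is an intersection of at most $12r$ conjugates of $M$.
\end{proof}

Using Lemma \ref{many}, we choose $1\neq y\in G$ with $|S(y)|\geq|G|/(4n^3)$. Set
\[S:=S(y),\qquad H:=C_G(y),\qquad k:=8n^3,\]
and let $\delta(g):=[H:H\cap H^g]$ for $g\in\Gamma$. Note that $H<G$, and that $k\leq n^6$ because $n\geq2$. The next lemma is the key step. It says that $H$ is large and is close to many of its conjugates.

\begin{lemma}\label{key}
\begin{enumerate}[$(i)$]
\item $|G|\leq4n^3|H|^2$.
\item The set $S^*:=\{a\in S\mid\delta(a)\leq k\}$ has at least $|G|/k$ elements.
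\end{enumerate}
\end{lemma}
\begin{proof}
For $a\in Gx$, the element $y^a$ lies in the $G$-conjugacy class $Z$ of $y^x$, and $|Z|=[G:H]$. For $z\in Z$ let $S_z:=\{a\in S\mid y^a=z\}$. These sets partition $S$.

Suppose that $a,b\in S_z$. By Lemma \ref{triangle}, $z\in H$ and
\[z^a=y^{a^2}=(yz)^{-1}=y^{b^2}=z^b.\]
So $a$ and $b$ agree in their action on $z$ as well as on $y$. Hence $ab^{-1}$ lies in $C_G(y)\cap C_G(z)=H\cap H^a$, and therefore
\begin{equation}\label{fibre}
|S_z|\leq|H|/\delta(a)\qquad\text{whenever }a\in S_z.
\end{equation}
Since $S_z$ is empty unless $z\in H$, we get $|S|\leq|H|^2$, which gives $(i)$. Also, by \eqref{fibre}, each $S_z$ which meets $S\setminus S^*$ has fewer than $|H|/k$ elements. Thus $|S\setminus S^*|\leq|Z||H|/k=|G|/k$. As $|S|\geq2|G|/k$, this gives $(ii)$.
\end{proof}

\begin{lemma}\label{allconj}
Either $G$ has a proper subgroup of index at most $k$, or $\log\delta(g)\leq900\,n^{5/2}\log n$ for every $g\in\Gamma$.
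\end{lemma}
\begin{proof}
Let $R:=\{g\in G\mid\delta(g)\leq k^2\}$. By Lemma \ref{delta}, $1\in R=R^{-1}$ and $R$ contains $S^*(S^*)^{-1}$. So $|R|\geq|G|/k$ by Lemma \ref{key}$(ii)$. If $\langle R\rangle\neq G$, then the first alternative holds.

Suppose that $\langle R\rangle=G$ and set $j:=\lfloor kD^{-1/3}\rfloor$. Then $j\leq8n^{5/2}$ and $(j+1)|R|>D^{-1/3}|G|$. Lemma \ref{growth} and Theorem \ref{gowers}$(ii)$ show that $G=R^{9j+3}$. For $a\in S^*$ we have $\Gamma=G\cup Ga\cup Ga^{-1}$. Hence, by Lemma \ref{delta}, every $g\in\Gamma$ satisfies
\[\delta(g)\leq k^{18j+7}\leq k^{150n^{5/2}}\leq n^{900n^{5/2}}.\qedhere\]
\end{proof}

\begin{proof}[Proof of Theorem A]
If $d(G)<2n^{3/2}$, then $(i)$ holds and $|G|\leq25^{4n^3}$ by Theorem \ref{jordan}. Otherwise Hypothesis A holds, and we consider the two alternatives of Lemma \ref{allconj}.

If $G$ has a proper subgroup of index at most $k$, then Lemma \ref{base} gives $|G|\leq k^{12\log n}$, so $\log|G|\leq72(\log n)^2$.

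In the other case we apply Lemma \ref{base} to $H$. There are $g_1,\dots,g_s\in\Gamma$ with $s\leq12\log n$ and $H^{g_1}\cap\dots\cap H^{g_s}=1$. Hence $|H|\leq\delta(g_1)\cdots\delta(g_s)$, and so $\log|H|\leq10800\,n^{5/2}(\log n)^2$. By Lemma \ref{key}$(i)$,
\[\log|G|\leq5\log n+21600\,n^{5/2}(\log n)^2.\]
So $(ii)$ holds in both cases. The last assertion of the theorem follows because $(\log n)^2/n^{1/2}$ is bounded.
\end{proof}

\section{Groups with Many Elements of Order Three}\label{sec:B}

When we know only that $T$ is large, Lemma \ref{base} is not available. We argue instead with the set of those $g\in\Gamma$ for which $y^g$ commutes with $y$. By Lemma \ref{triangle}, this set is dense and is closed under completing certain three-term progressions. We show that, if $d(G)$ is large, the only such set is $\Gamma$.

\subsection{Progressions in Cosets}

In this subsection $G\neq1$, $\Gamma=G\rtimes\langle x\rangle$ with $x$ of order three, and $D=d(G)$. We fix a coset $X_0$ of $G$ in $\Gamma$ and set $X_1:=xX_0$ and $X_2:=x^2X_0$. In every average, the variables $a$ and $b$ range over $Gx$.

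The mixing theorem of \cite{BHR} does not apply to $\Gamma$, which has non-principal linear characters, so we prove the version we need. The Cauchy--Schwarz steps and changes of variable follow \cite{Tao,Peluse,BHR}, with the final step written as a bound for the norm of an operator.

\begin{lemma}\label{operator}
Let $Q:X_2\times G\to\mathbb{R}$ satisfy $\E_{v\in X_2}Q(v,l)=0$ for every $l\in G$. Define $\widetilde Q:X_0\times G\to\mathbb{R}$ by $\widetilde Q(u,h):=\E_a\,Q(a^2u,aha^{-1})$. Then $\|\widetilde Q\|\leq\|Q\|/D$.
\end{lemma}
\begin{proof}
Let $V$ be the space of complex functions on $X_2\times G$. The formulae
\[(L_g\varphi)(v,l):=\varphi(g^{-1}v,l),\qquad(K_g\varphi)(v,l):=\varphi(v,g^{-1}lg)\]
define commuting unitary representations $L$ and $K$ of $G$ on $V$. We have
\[\|\widetilde Q\|^2=\E_{a,b,u,h}\,Q(a^2u,aha^{-1})\,Q(b^2u,bhb^{-1}).\]
Replace the variables $b,u,h$ by $w:=ab^{-1}\in G$, $v:=a^2u$ and $l:=aha^{-1}$. Then $b^2u=(awa^{-1}w)^{-1}v$ and $bhb^{-1}=w^{-1}lw$. Therefore $\|\widetilde Q\|^2=\langle\Phi Q,Q\rangle$, where
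\[\Phi:=\E_{w\in G}\bigl(\E_a\,L_{awa^{-1}}\bigr)L_wK_w.\]

Let $V_\chi$ be the isotypic component of $L$ belonging to $\chi\in\Irr(G)$. It is invariant under both $L$ and $K$. Define $\theta\in\Irr(G)$ by $\theta(w):=\chi(xwx^{-1})$. As $a$ runs over $Gx$, the element $awa^{-1}$ runs evenly over the $G$-class of $xwx^{-1}$. So $\E_aL_{awa^{-1}}$ acts on $V_\chi$ as the scalar $\theta(w)/\chi(1)$. Now $w\mapsto L_wK_w$ is a unitary representation of $G$, and $\theta(1)\,\E_w\,\theta(w)L_wK_w$ is the orthogonal projection onto its $\overline\theta$-isotypic component. Hence $\Phi$ acts on $V_\chi$ as $\chi(1)^{-2}$ times an orthogonal projection.

By assumption, $Q$ is orthogonal to the component belonging to the principal character. Thus $\langle\Phi Q,Q\rangle\leq\|Q\|^2/D^2$.
\end{proof}

\begin{lemma}\label{mean}
For $i\in\{0,1,2\}$ let $\varphi_i:X_i\to\mathbb{R}$ have mean $\mu_i$. Then
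\[\bigl|\E_a\E_{g\in X_0}\,\varphi_0(g)\varphi_1(ag)\varphi_2(a^2g)-\mu_0\mu_1\mu_2\bigr|
\leq(2/D)^{1/2}\|\varphi_0\|\|\varphi_1\|\|\varphi_2\|.\]
\end{lemma}
\begin{proof}
The average on the left equals $\E_{s\in X_1}\varphi_1(s)W(s)$, where
\[W(s):=\E_a\,\varphi_0(a^{-1}s)\varphi_2(as).\]
If $\varphi_2$ is constant, then this average is exactly $\mu_0\mu_1\mu_2$. We may therefore replace $\varphi_2$ by $\varphi_2-\mu_2$ and assume that $\mu_2=0$. By the Cauchy--Schwarz inequality, it is enough to prove that $\|W\|^2\leq2\|\varphi_0\|^2\|\varphi_2\|^2/D$.

Define $P(u,h):=\varphi_0(u)\varphi_0(hu)$ on $X_0\times G$ and $Q(v,l):=\varphi_2(v)\varphi_2(l^{-1}v)$ on $X_2\times G$. Then $\|P\|=\|\varphi_0\|^2$ and $\|Q\|=\|\varphi_2\|^2$. The substitution $u:=a^{-1}s$, $h:=b^{-1}a$ gives
\[\|W\|^2=\E_{s,a,b}\,\varphi_0(a^{-1}s)\varphi_0(b^{-1}s)\varphi_2(as)\varphi_2(bs)
=\E_{u,h,a}\,P(u,h)\,Q(a^2u,aha^{-1}).\]
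Set $p(h):=\E_uP(u,h)$ and $q(l):=\E_vQ(v,l)$, and write $Q(v,l)=q(l)+Q^\circ(v,l)$. Then $\|Q^\circ\|\leq\|Q\|$. By Lemma \ref{operator}, the contribution of $Q^\circ$ to the last average is at most $\|P\|\|Q\|/D$.

By Corollary \ref{cosets}, $q$ has mean zero, $\|q\|\leq D^{-1/2}\|\varphi_2\|^2$ and $\|p-\mu_0^2\|\leq D^{-1/2}\|\varphi_0\|^2$. So the contribution of $q$ is
\[\E_a\E_h\,(p(h)-\mu_0^2)\,q(aha^{-1})\leq\|\varphi_0\|^2\|\varphi_2\|^2/D.\]
Adding the two contributions gives the required bound.
\end{proof}

The progressions in our application have their differences in a prescribed set. We therefore need to know that almost every difference behaves like the average.

\begin{lemma}\label{variance}
For $i\in\{0,1,2\}$ let $Y_i\subseteq X_i$ have density $\gamma_i$. For $a\in Gx$ let $F(a)$ be the density of $\{g\in Y_0\mid ag\in Y_1,\ a^2g\in Y_2\}$. Then
\[\E_a\,(F(a)-\gamma_0\gamma_1\gamma_2)^2\leq9\gamma_0\gamma_1D^{-1/2}.\]
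\end{lemma}
\begin{proof}
Let $\varphi_0$ and $\varphi_1$ be the characteristic functions of $Y_0$ and $Y_1$, and let $\varphi_2$ be that of $Y_2$ minus $\gamma_2$. Then $\varphi_2$ has mean zero and $|\varphi_2|\leq1$. We have $F=\gamma_2F_1+F_2$, where
\[F_1(a):=\E_{g\in X_0}\,\varphi_0(g)\varphi_1(ag),\qquad
F_2(a):=\E_{g\in X_0}\,\varphi_0(g)\varphi_1(ag)\varphi_2(a^2g).\]
Corollary \ref{cosets} gives $\|F_1-\gamma_0\gamma_1\|\leq(\gamma_0\gamma_1/D)^{1/2}$.

For $t\in G$ set $\varphi_{i,t}(g):=\varphi_i(g)\varphi_i(gt)$, and let $m_i(t)$ be the mean of $\varphi_{i,t}$. Then
\[F_2(a)^2=\E_{t\in G}\E_{g\in X_0}\,\varphi_{0,t}(g)\varphi_{1,t}(ag)\varphi_{2,t}(a^2g).\]
For $i\in\{0,1\}$ we have $\|\varphi_{i,t}\|^2=m_i(t)\leq\gamma_i$ and $\E_t\,m_i(t)=\gamma_i^2$. Moreover $\|\varphi_{2,t}\|\leq1$, and $\E_t|m_2(t)|\leq\|m_2\|\leq D^{-1/2}$ by Corollary \ref{cosets}. Applying Lemma \ref{mean} for each $t$, and then the Cauchy--Schwarz inequality, we obtain
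\begin{align*}
\|F_2\|^2&\leq\E_t\,m_0(t)m_1(t)|m_2(t)|+(2/D)^{1/2}\,\E_t\,(m_0(t)m_1(t))^{1/2}\\
&\leq(1+\sqrt2)\gamma_0\gamma_1D^{-1/2}.
\end{align*}
Hence $\|F-\gamma_0\gamma_1\gamma_2\|\leq\|F_1-\gamma_0\gamma_1\|+\|F_2\|\leq3(\gamma_0\gamma_1)^{1/2}D^{-1/4}$.
\end{proof}

\subsection{The Proof of Theorem B}

Suppose that Theorem B fails for $G$. Then Hypothesis \ref{hyp} holds with $n\geq1$ and $d(G)\geq(3n)^{18}$. In particular $G$ is perfect, so $G\neq\sol(G)$. Passing to $G/\sol(G)$ decreases neither $d(G)$ nor the density of $T$. It is therefore enough to derive a contradiction from the following.

\begin{hypB}
Hypothesis \ref{hyp} holds, $\sol(G)=1$ and $D\geq(3n)^{18}$.
\end{hypB}

Set $\epsilon:=1/(4n^3)\leq1/4$. Since $3^9\geq300\cdot4^3$, we have
\begin{equation}\label{Dlarge}
D^{1/2}\geq300\,\epsilon^{-3}.
\end{equation}
Using Lemma \ref{many}, choose $1\neq y\in G$ such that $S:=S(y)$ has density at least $\epsilon$. Define
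\[U:=\{g\in\Gamma\mid y^g\in C_G(y)\},\]
and let $\beta_i$ be the density of $U_i:=U\cap Gx^i$, where subscripts are read modulo three.

\begin{lemma}\label{closed}
\begin{enumerate}[$(i)$]
\item $\beta_1\geq\epsilon$ and $\beta_2\geq\epsilon$.
\item Let $a\in S$ and $g\in\Gamma$. If two of $g$, $ag$ and $a^2g$ lie in $U$, then so does the third.
\end{enumerate}
\end{lemma}
\begin{proof}
By Lemma \ref{triangle}, $S\subseteq U_1$ and $S^{-1}\subseteq U_2$. This proves $(i)$. The same lemma gives $y^gy^{ag}y^{a^2g}=1$, and $(ii)$ follows because $C_G(y)$ is a subgroup.
\end{proof}

\begin{lemma}\label{nearlyall}
We have $\beta_i>1-\epsilon/2$ for every $i$.
\end{lemma}
\begin{proof}
Apply Lemma \ref{variance} with $X_0=Gx^i$, $Y_0=U_i$, $Y_1=U_{i+1}$ and $Y_2=Gx^{i+2}\setminus U_{i+2}$. By Lemma \ref{closed}$(ii)$, the function $F$ vanishes on $S$. Hence
\[\epsilon\bigl(\beta_i\beta_{i+1}(1-\beta_{i+2})\bigr)^2\leq9\beta_i\beta_{i+1}D^{-1/2},\]
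and \eqref{Dlarge} gives
\begin{equation}\label{three}
\beta_i\beta_{i+1}(1-\beta_{i+2})^2\leq\tfrac3{100}\epsilon^2\qquad\text{for every }i.
\end{equation}
Taking $i=1$ and using Lemma \ref{closed}$(i)$, we get $(1-\beta_0)^2\leq3/100$, so $\beta_0>1/2$. Taking $i=0$ and $i=2$ now shows that $(1-\beta_2)^2$ and $(1-\beta_1)^2$ are at most $6\epsilon/100$. So all three densities exceed $1/2$. A final use of \eqref{three} gives $(1-\beta_i)^2\leq12\epsilon^2/100<\epsilon^2/4$ for every $i$.
\end{proof}

\begin{lemma}\label{everything}
$U=\Gamma$.
\end{lemma}
\begin{proof}
Let $g\in\Gamma$. As $a$ runs over $Gx$, each of $ag$ and $a^{-1}g$ runs over a coset of $G$. By Lemma \ref{nearlyall}, fewer than $\epsilon|G|$ elements $a\in Gx$ have $ag\notin U$ or $a^{-1}g\notin U$. Since $|S|\geq\epsilon|G|$, there is $a\in S$ for which both $ag$ and $a^2g=a^{-1}g$ lie in $U$. Lemma \ref{closed}$(ii)$ now gives $g\in U$.
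\end{proof}

By Lemma \ref{everything}, $y$ commutes with all of its conjugates. So $\langle y^G\rangle$ is a non-trivial abelian normal subgroup of $G$. This contradicts $\sol(G)=1$, and Theorem B is proved.

\section{Arbitrary Finite and Locally Finite Groups}\label{sec:C}

Both parts of Theorem C rest on the next lemma.

\begin{lemma}\label{radical}
Under Hypothesis \ref{hyp}, $[G:\sol(G)]$ is bounded in terms of $n$.
\end{lemma}
\begin{proof}
We may assume that $G$ is not soluble. The hypothesis then passes to $G/\sol(G)$, so we may also assume that $\sol(G)=1$. Let $N$ be the socle of $G$. It is a direct product of non-abelian simple groups and $G$ embeds in $\Aut(N)$, so it suffices to bound $|N|$.

Some coset of $N$ contains at least $|N|/n$ elements of $T$. Let $a$ be one of these elements, and write $N=N_1\times\dots\times N_r$, where each $N_i$ is the product of an $\langle a\rangle$-orbit of simple factors. Let $\alpha_i$ be the proportion of $g\in N_i$ with $(ga)^3=1$. For $g\in N$ we have $(ga)^3=gg^{a^2}g^a$, which can be computed in each $N_i$ separately. Hence $\alpha_1\cdots\alpha_r\geq1/n$.

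In particular, $N_i\langle a\rangle$ satisfies Hypothesis \ref{hyp}, and Theorem B gives $d(N_i)<(3n)^{18}$. Now $N_i$ is a direct product of one or three copies of a simple group $J$, and $d(N_i)=d(J)$. By Theorem \ref{jordan}, $|N_i|\leq m:=25^{3(3n)^{36}}$.

Suppose that $\alpha_i=1$, and choose $y\in N_i$ with non-trivial projection to each simple factor. Every element of $N_ia\cup N_ia^2$ has order three. So, by Lemma \ref{triangle}, $y$ commutes with every $N_i$-conjugate of $y^a$. These conjugates generate $N_i$, which has trivial centre, and we have a contradiction.

Thus $\alpha_i\leq1-1/m$ for every $i$, and $(1-1/m)^r\geq1/n$. This bounds $r$, and hence $|N|\leq m^r$, in terms of $n$.
\end{proof}

\begin{proof}[Proof of Theorem C]
Part $(ii)$ is Lemma \ref{radical} with $x$ acting trivially.

For $(i)$, first let $G$ be finite, and let $x$ be an automorphism with $x^3=1$ and at most $n$ fixed points. By Lemma \ref{radical}, and by Theorem \ref{soluble} applied to $\sol(G)$, the group $G$ has a subgroup of class at most $c_0$ whose index is bounded in terms of $n$. The core of this subgroup is normal and has index at most $f(n)$, for a suitable function $f$.

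Now let $G$ be locally finite. It is the directed union of its finite $x$-invariant subgroups. For each such subgroup $M$, let $\mathcal{N}(M)$ be the set of normal subgroups of $M$ of class at most $c_0$ and index at most $f(n)$. These sets are finite and non-empty, and they form an inverse system under the maps given by intersection. Their inverse limit is therefore non-empty. The union of the subgroups in any member of the inverse limit is a normal subgroup of $G$ of class at most $c_0$ and index at most $f(n)$.
\end{proof}

\end{document}
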